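\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{{\mathbb R}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dv}{\operatorname{div}}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{prop}[teo]{Proposition}

\title{Degenerate confinement in Langevin dynamics\\ and the Helffer--Nier conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Helffer and Nier conjectured that the Kramers--Fokker--Planck operator has compact resolvent exactly when the Witten Laplacian does. We prove this for every polynomial potential that is bounded below, where both properties amount to superlinear growth. We disprove it in general, with the polynomial $x^3y^3-3xy$ and with an analytic confining potential. For polynomial potentials we also show that the Poincar\'e and logarithmic Sobolev inequalities imply exponential convergence of the Langevin dynamics, in $L^2$ and in entropy respectively, with no assumption on the Hessian. The first implication fails for general smooth potentials.
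\end{abstract}

\section{Introduction}

A particle moving in a potential and in contact with a heat bath has two classical descriptions, both present in the work of Kramers \cite{Kr}. One keeps the inertia and gives a degenerate diffusion in phase space. The other neglects the inertia and gives a reversible diffusion in configuration space. They have the same equilibrium distribution of positions, and one would like to know whether they approach it in the same way.

Let $V:\R^n\to\R$ be smooth, let $\gamma$ be the standard Gaussian measure in the velocity $v\in\R^n$, and put
$$H=V(x)+|v|^2/2,\qquad \nu=e^{-V}dx,\qquad \mu=\nu\otimes\gamma.$$
The first description is governed by the \emph{Kramers--Fokker--Planck operator} on $L^2(\mu)$,
$$K=X+\cN,\qquad X=v\cdot\nabla_x-\nabla V\cdot\nabla_v,\qquad \cN=-\Delta_v+v\cdot\nabla_v,$$
and the second by the \emph{Witten Laplacian} $A=-\Delta+\nabla V\cdot\nabla$ on $L^2(\nu)$. Conjugation by the square root of the density gives their other usual forms,
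\begin{equation}\label{flat}
X-\Delta_v+|v|^2/4-n/2\qquad\text{and}\qquad -\Delta+|\nabla V|^2/4-\Delta V/2 .
\end{equation}

The harmonic oscillator $V=\omega^2x^2/2$ already shows a difference. The spectral gap of $A$ is $\omega^2$, while that of $K$ equals $1/2$ for every $\omega\geq1/2$. A stiff direction makes the reversible diffusion relax quickly, but it only makes the inertial particle oscillate quickly. The delicate potentials are therefore those with valleys that become steeper and steeper on their way to infinity.

H\'erau and Nier \cite{HeN} proved that $K$ has compact resolvent for potentials of high degree satisfying an ellipticity condition at infinity; see also \cite{EH}. In \cite{HN}, Helffer and Nier extended this result, showed that the compactness of the resolvent always passes from $K$ to $A$, and proposed the following.

\medskip
\noindent\textbf{Conjecture} (\cite{HN}, Conjecture 1.2). \emph{$K$ has compact resolvent if and only if $A$ has compact resolvent.}
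\medskip

Li \cite{Li1,Li2} obtained compactness under conditions comparing the second derivatives of $V$, or the eigenvalues of its Hessian, with powers of $|\nabla V|$. Ben Said, Nier and Viola \cite{BNV} treated the polynomials of degree at most two. Ben Said \cite{BS1,BS2} treated classes of polynomials of higher degree and of homogeneous potentials, under conditions on the Hessian where the gradient is small.

The parallel question for the spectral gap has a similar history. A Poincar\'e inequality for $\nu$ is known to give exponential convergence for $K$ when $|D^2V|\leq C(1+|\nabla V|)$ or under close variants \cite{Vi,DMS,CLW}, and under lower bounds on the Hessian \cite{EL}. Lyapunov functions give convergence in weighted norms when $x\cdot\nabla V$ dominates $V$ \cite{MSH}, or when $|D^2V|$ is small with respect to $|\nabla V|^2$ \cite{HM,BGH}. Convergence in entropy was obtained in \cite{Vi} for a bounded Hessian and in \cite{CGMZ} for certain superquadratic potentials.

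To the best of our knowledge, the conjecture was open for general polynomials, and none of these results covers a potential as simple as
\begin{equation}\label{example}
V(x,y)=x^2+y^2+x^6(y-x^2)^2 .
\end{equation}
Along the parabola $y=x^2$ its gradient has order $x^2$ and its Hessian has order $x^8$. Its Hessian has no lower bound, and neither has its radial derivative.

In this paper we remove every assumption on the derivatives of the potential. The idea comes from the theory of strong constraints. For a degenerate potential $g(r)$ constraining to a hypersurface $r=0$, Burgos \cite{Bu} extended the weak virial theorem of Bornemann \cite{Bo} by multiplying the equation of motion by $g/g'$. In other words, he used a vector field $\xi$ with \emph{bounded derivative} such that the derivative of the potential along $\xi$ is the potential itself. The stiffness then disappears from the computation. We construct such a field near infinity, whatever the shape of the valleys, in the following class.

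\bigskip
\noindent\textbf{Hypothesis:} The potential $V:\R^n\to\R$ is \emph{tame}, meaning that
\begin{enumerate}
\item it is of class $C^\infty$;
\item it is definable in a polynomially bounded o-minimal structure on the real field.
\end{enumerate}
\bigskip

Some comments on this class may be helpful.
\begin{itemize}
\item It contains all polynomials and, more generally, all smooth semialgebraic functions. The reader may keep polynomials in mind throughout.
\item If $V$ is tame and tends to $+\infty$, then $\min_{|x|=r}V\sim c\,r^\kappa$ for some $c,\kappa>0$. We call $\kappa$ the \emph{growth exponent}. A polynomial can have a growth exponent much smaller than its degree.
\item If $V$ is tame and $\nu$ is finite, then $V\geq-C(1+|x|)$, by Lemma \ref{pointwise}.
\end{itemize}
We write $\jp{x}=(1+|x|^2)^{1/2}$. An unlabelled norm is that of $L^2(\mu)$, which reduces to that of $L^2(\nu)$ on functions of $x$.

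\begin{teo}\label{Main}
Let $V$ be tame with $V\geq-C(1+|x|)$. The following are equivalent:
\begin{enumerate}
\item[(i)] $K$ has compact resolvent.
\item[(ii)] $e^{-tK}$ is compact for every $t>0$.
\item[(iii)] $A$ has compact resolvent.
\item[(iv)] $V(x)/|x|\to+\infty$ as $|x|\to\infty$.
\end{enumerate}
In this case the growth exponent satisfies $\kappa>1$ and
\begin{equation}\label{weighted}
\|\jp{x}^{2(\kappa-1)/3}u\|\leq C\big(\|(K-i\lambda)u\|+\|u\|\big),\qquad u\in D(K),\ \lambda\in\R .
\end{equation}
\end{teo}

\begin{cor}\label{Main_Cor}
The Helffer--Nier conjecture holds for every polynomial that is bounded below, and for every polynomial with $e^{-V}$ integrable.
\end{cor}

The theorem applies to $|x|^2+Q(x)^2$ for every polynomial $Q$, and in particular to \eqref{example}. Note that the criterion (iv) involves no derivative of $V$.

The same multiplier settles the question of the spectral gap. When $\nu$ is finite, let $\Pi u$ denote the mean value of $u$ with respect to $\mu$.

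\begin{teo}\label{Gap}
Let $V$ be tame with $\nu$ finite. The following are equivalent:
\begin{enumerate}
\item[(i)] There are $C,\omega>0$ such that $\|e^{-tK}-\Pi\|\leq Ce^{-\omega t}$ for $t\geq0$.
\item[(ii)] $\nu$ satisfies a Poincar\'e inequality, $\|g-\Pi g\|\leq C\|\nabla g\|$ for $g\in C_c^\infty(\R^n)$.
\item[(iii)] $\liminf_{|x|\to\infty}V(x)/|x|>0$.
\end{enumerate}
\end{teo}

For $u\geq0$, put $\Ent(u)=\int u\log(u/\Pi u)\,d\mu$.

\begin{teo}\label{Entropy}
Let $V$ be tame with $\liminf_{|x|\to\infty}V(x)/|x|^2>0$; this growth holds whenever $\nu$ is finite and satisfies a logarithmic Sobolev inequality. Then there are $C,\omega>0$ such that
$$\Ent(e^{-tK}u)\leq Ce^{-\omega t}\,\Ent(u),\qquad t\geq 0,$$
for every $u\geq0$ of finite entropy.
\end{teo}

A second feature of strong constraints, also central in \cite{Bo,Bu}, is that the transverse energy varies at a bounded rate however stiff the potential is. A particle can thus stay for a time of order one in a narrow groove that the reversible diffusion leaves at once. This is Kramers' regime of energy diffusion \cite{Kr}. It shows that neither tameness nor the lower bound can be dropped in Theorem \ref{Main}, and that tameness cannot be dropped in Theorem \ref{Gap}.

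\begin{teo}\label{Counter}
The Helffer--Nier conjecture is false in general. More precisely:
\begin{enumerate}
\item[(a)] For $V=x^3y^3-3xy$ on $\R^2$, the resolvent of $A$ is compact and that of $K$ is not.
\item[(b)] The same is true for $V=x^2+\sin(x^3)$ on $\R$.
\item[(c)] There is a smooth potential on $\R^2$, bounded below, such that $\nu$ is finite and satisfies a Poincar\'e inequality, while $\|e^{-tK}-\Pi\|$ does not decay exponentially.
\end{enumerate}
\end{teo}

The constants in Theorems \ref{Main}--\ref{Entropy} are not explicit. We give no criterion for the polynomials that violate the lower bound in Theorem \ref{Main}.

Multipliers of the form $\xi(x)\cdot v$ have a long history. They appear with $\xi=x$ in \cite{MSH}, with $\xi=\nabla V/|\nabla V|^2$ in \cite{HM}, and in the work of Palamodov on instability \cite{Pa}. Lipschitz vector fields adapted to a tame function also arise in the theory of Lipschitz stratifications \cite{Par,NV}. Our field is obtained instead from a selection theorem of Fefferman and Shvartsman \cite{FS}.

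\section{Preliminaries on tame potentials}

From now on, $c$ and $C$ denote positive constants that may change from line to line. We need three standard facts about a polynomially bounded o-minimal structure; see \cite{vdD,Mi}.
\begin{enumerate}
\item[(T1)] A definable subset of $\R$ is a finite union of points and intervals. A definable family of nonempty sets has a definable selection.
\item[(T2)] A definable curve $z:(R_0,\infty)\to\R^m$ is eventually $C^1$. Either it is eventually zero, or there are $c>0$ and $a\in\R$ such that, as $R\to\infty$,
$$|z(R)|\sim cR^a,\qquad Rz'(R)=a\,z(R)+o(|z(R)|).$$
\item[(T3)] If $V$ is tame, there is an integer $d\geq1$ such that $|\nabla V|+|D^2V|\leq R^d$ on the ball $|x|\leq2R$, for all large $R$.
\end{enumerate}
In (T2), the first relation is the power asymptotics of \cite{Mi}. The second follows for each component $h$ from l'H\^opital's rule, since the definable function $Rh'/h$ has a limit. Fact (T3) holds because derivatives and suprema of definable functions are definable.

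\begin{lema}\label{pointwise}
Let $V$ be tame, $b\geq0$ and $a>0$. If $\int e^{b|x|^a}d\nu<\infty$, then
$$V(x)\geq b(|x|-1)^a-C\log|x|\qquad\text{for large }|x|.$$
\end{lema}
\begin{proof}
By (T3), $V\leq V(x)+1$ on the ball of centre $x$ and radius $|x|^{-d}$. Integrating over this ball gives $|x|^{-nd}e^{b(|x|-1)^a-V(x)}\leq C$.
\end{proof}

The next lemma is Agmon's classical argument.

\begin{lema}\label{Agmon}
Let $V$ be tame and $M,R>0$. Suppose that $\int e^{-2M|x|}d\nu<\infty$ and that
\begin{equation}\label{exterior}
\|\nabla g\|\geq2M\|g\|,\qquad g\in C_c^\infty(\{|x|>R\}).
\end{equation}
Then $\liminf_{|x|\to\infty}V(x)/|x|\geq2M$.
\end{lema}
\begin{proof}
Let $\chi$ be smooth, equal to $0$ for $|x|\leq R+1$ and to $1$ for $|x|\geq R+2$. For $T>0$ put
$$g=\chi e^{\varphi},\qquad \varphi=M\min(|x|,2T-|x|).$$
Both $g$ and $\nabla g$ are in $L^2(\nu)$, so \eqref{exterior} holds for $g$ by truncation and mollification. Since $|\nabla\varphi|\leq M$,
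$$2M\|g\|\leq\|\nabla g\|\leq M\|g\|+\|e^{M|x|}\nabla\chi\|.$$
Letting $T\to\infty$ gives $\int e^{2M|x|}d\nu<\infty$, and Lemma \ref{pointwise} applies.
\end{proof}

The following finiteness principle is the one deep result that we use.

\begin{teo}[\cite{FS}, Theorem 1.1]\label{FSthm}
Let $S$ be a metric space and $\Lambda>0$. For each $x\in S$, let $F(x)\subset\R^n$ be nonempty, compact and convex. Suppose that the restriction of $F$ to every subset of at most $2^n$ points has a $\Lambda$-Lipschitz selection. Then $F$ has a $C_n\Lambda$-Lipschitz selection on $S$, where $C_n$ depends only on $n$.
\end{teo}

\section{Preliminaries on the kinetic operator}

In this section $V$ is any smooth function. The operator $A$ is defined by closing the form $\|\nabla g\|^2$ on $C_c^\infty(\R^n)$. It has compact resolvent if and only if the set of $g\in C_c^\infty$ with $\|g\|+\|\nabla g\|\leq1$ is relatively compact in $L^2(\nu)$.

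The operator $K$ is the closure of $X+\cN$ on $C_c^\infty(\R^{2n})$, and it is maximal accretive (\cite{HN}, Proposition 5.5). Changing $v$ to $-v$, the same is true for the closure of $-X+\cN$, which is therefore $K^*$. Hence $D(K)$ consists of all $u\in L^2(\mu)$ such that the distribution $(X+\cN)u$ is in $L^2(\mu)$. In particular, a function $g\in C_c^\infty(\R^n)$ of the position alone is in $D(K)$, and
\begin{equation}\label{lift}
\|Kg\|=\|v\cdot\nabla g\|=\|\nabla g\| .
\end{equation}
If $\nu$ is finite, then $K1=K^*1=0$. If moreover $V$ is bounded below, $e^{-tK}$ is the transition semigroup of a nonexplosive Langevin diffusion with invariant measure $\mu$. It is then a positive contraction on every $L^p(\mu)$.

Let $u\in C_c^\infty(\R^{2n})$, $\lambda\in\R$ and $f=(K-i\lambda)u$. The flow of $X$ preserves $\mu$, and $\cN=\nabla_v^*\nabla_v$. So every real smooth function $G$ satisfies the \emph{virial identity}
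\begin{equation}\label{virial}
\re\,(f,Gu)=-\frac12\int|u|^2XG\,d\mu+\int G|\nabla_vu|^2d\mu+\re\int\bar u\,\nabla_vu\cdot\nabla_vG\,d\mu .
\end{equation}
The parameter $\lambda$ does not appear on the right. With $G=1$,
\begin{equation}\label{energy}
\|\nabla_vu\|^2\leq\|f\|\,\|u\| .
\end{equation}
By density, \eqref{energy} holds on $D(K)$, and so does \eqref{virial} when $G$ has compact support. An integration by parts also gives
\begin{equation}\label{gauss}
\int|v|^2|h|^2d\gamma\leq4\int|\nabla h|^2d\gamma+2n\int|h|^2d\gamma .
\end{equation}

The next lemma is a case of the hypoelliptic estimates of Bouchut \cite{Bou}. We include its short proof. Its norms refer to the Lebesgue measure in $v$.

\begin{lema}\label{averaging}
Let $\tau\in\R$, $k\in\R^n$, $w\in H^1(\R^n)$ and $g_0,g_1\in L^2(\R^n)$ satisfy $i(\tau+k\cdot v)w=g_0+\dv g_1$. Then
$$|k|^{1/3}\|w\|_2\leq CB,\qquad B=\|w\|_{H^1}+\|g_0\|_2+\|g_1\|_2,$$
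with an absolute constant $C$.
\end{lema}
\begin{proof}
Assume $k\neq0$ and put $\sigma=\tau+k\cdot v$, $a=|k|^{2/3}$ and $h=\sigma/(\sigma^2+a^2)$. Then $|h|\leq1/a$ and $|\nabla h|\leq|k|/a^2$. Testing the equation with $h\bar w$ gives
$$\frac12\int_{|\sigma|\geq a}|w|^2dv\leq\int\sigma h|w|^2dv\leq|k|^{-2/3}B^2+|k|^{-1/3}B\|w\|_2 .$$
The slab $|\sigma|<a$ has width $2|k|^{-1/3}$. Comparing $w$ with its translate by this width,
$$\int_{|\sigma|<a}|w|^2dv\leq2\int_{|\sigma|\geq a}|w|^2dv+8|k|^{-2/3}B^2 .$$
Adding the two estimates and using Young's inequality gives the result.
\end{proof}

\begin{lema}\label{local}
Let $u_j\in D(K)$ and $\lambda_j\in\R$ be such that $\|u_j\|+\|(K-i\lambda_j)u_j\|$ is bounded. Then $(u_j)$ is relatively compact in $L^2_{\rm loc}(\R^{2n})$. If $|\lambda_j|\to\infty$, then $u_j\to0$ in $L^2_{\rm loc}$.
\end{lema}
\begin{proof}
We drop the index. Fix $\chi\in C_c^\infty(\R^{2n})$, supported in $|v|\leq R$, and put $w=\chi u$. Then $(v\cdot\nabla_x-i\lambda)w=g_0+\dv_vg_1$, where $g_1=\nabla_vw$ and
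$$g_0=\chi(K-i\lambda)u+(K\chi)u-2\nabla_v\chi\cdot\nabla_vu+(\nabla V-v)\cdot\nabla_vw .$$
By \eqref{energy}, $w$, $g_0$ and $g_1$ are bounded in $L^2(\R^{2n})$. Take the Fourier transform in $x$, and let $B(k)$ be the quantity in Lemma \ref{averaging}. As $\int B(k)^2dk$ is bounded, $w$ is bounded in $H^{1/3}(\R^{2n})$. This proves the first assertion.

Now let $|\lambda|\geq1$. If $2R|k|\leq|\lambda|$, testing the equation with $\overline{\hat w}$ gives $|\lambda|\,\|\hat w(k)\|_2^2\leq CB(k)^2$. Otherwise Lemma \ref{averaging} gives $|\lambda|^{2/3}\|\hat w(k)\|_2^2\leq CB(k)^2$. Hence $|\lambda|^{1/3}\|w\|_2$ is bounded.
\end{proof}

Finally, we recall two facts about semigroups. The first combines Theorems II.4.20 and II.4.29 in \cite{EN}. The second is the Gearhart--Pr\"uss theorem (\cite{EN}, Theorem V.1.11), for a contraction semigroup.

\begin{prop}\label{semigroup}
Let $L$ be a maximal accretive operator on a Hilbert space.
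\begin{enumerate}
\item[(i)] If $L$ has compact resolvent and $\|(L+1-i\lambda)^{-1}\|\to0$ as $|\lambda|\to\infty$, $\lambda\in\R$, then $e^{-tL}$ is compact for $t>0$. Conversely, a compact semigroup has a generator with compact resolvent.
\item[(ii)] If $\|u\|\leq C\|(L-i\lambda)u\|$ for all $u\in D(L)$ and $\lambda\in\R$, then $\|e^{-tL}\|$ decays exponentially.
\end{enumerate}
\end{prop}

\section{The proof}

\subsection{A Lipschitz virial multiplier}

Throughout this subsection, $V$ is tame and tends to $+\infty$, with growth exponent $\kappa$. We look for a field with bounded derivative along which $V$ grows at a logarithmic rate at least one. For a bounded number of points, suitable values are given by the velocities of definable curves through them. Theorem \ref{FSthm} then passes from a bounded number of points to all of them.

Let $d$ be as in (T3). For $R>0$ and $x$ in the shell $S_R=\{R/2\leq|x|\leq2R\}$, consider the compact convex set
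$$F_R(x)=\big\{w\in\R^n:\ |w|\leq3R,\quad w\cdot\nabla V(x)\geq\tfrac{\kappa}{2}V(x)\big\}.$$

\begin{lema}\label{finite}
Fix $N\geq1$. For all large $R$ and all $x_1,\dots,x_N\in S_R$, there are $w_i\in F_R(x_i)$ such that
$$|w_i-w_k|\leq(d+2)\,|x_i-x_k|,\qquad 1\leq i,k\leq N .$$
\end{lema}
\begin{proof}
The set of $(R,x_1,\dots,x_N)$ for which the conclusion fails is definable. Suppose that its projection to the $R$-axis is unbounded. By (T1), there are definable curves $x_i(R)\in S_R$ for which the conclusion fails at every large $R$.

Each $|x_i|$ has exponent $1$ in (T2). Each $V(x_i)$ has an exponent at least $\kappa$, because $V(x_i)\geq cR^\kappa$. Therefore, for large $R$,
\begin{equation}\label{arcs}
|Rx_i'|\leq3R,\qquad Rx_i'\cdot\nabla V(x_i)=R\frac{d}{dR}V(x_i)\geq\frac{3\kappa}{4}V(x_i).
\end{equation}

Call $i$ and $k$ equivalent if $|x_i-x_k|=O(R^{-d-1})$. Choose a representative in each class, denote by $i^*$ that of $i$, and define
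$$w_i=R\,x_{i^*}' .$$
By (T3),
$$w_i\cdot\nabla V(x_i)=w_i\cdot\nabla V(x_{i^*})+O(1),\qquad V(x_i)=V(x_{i^*})+O(1).$$
Since $V(x_i)\to+\infty$, \eqref{arcs} shows that $w_i\in F_R(x_i)$ for large $R$.

If $i$ and $k$ are equivalent, then $w_i=w_k$. Otherwise, $z=x_{i^*}-x_{k^*}$ has an exponent $a$ with $-d-1<a\leq1$, so that $|x_i-x_k|\sim|z|$. By (T2),
$$|w_i-w_k|=|Rz'|=(|a|+o(1))\,|x_i-x_k|\leq(d+2)\,|x_i-x_k|$$
for large $R$. The conclusion thus holds along the curves, a contradiction.
\end{proof}

\begin{prop}\label{field}
There is a smooth vector field $\xi$ on $\R^n$ such that, for every $x$,
$$|\xi(x)|\leq C|x|,\qquad|D\xi(x)|\leq C,\qquad\xi(x)\cdot\nabla V(x)\geq V(x)-C .$$
\end{prop}
\begin{proof}
Apply Lemma \ref{finite} with $N=2^n$, and then Theorem \ref{FSthm}. For every large $j$, say $j\geq j_0$, we get a selection $\xi_j$ of $F_{2^j}$ on $S_{2^j}$ with Lipschitz constant $C_n(d+2)$. We may assume that $V>0$ on these shells.

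Choose $\psi\in C_c^\infty((1/2,2))$, $\psi\geq0$, with $\sum_{j\in\mathbb Z}\psi(2^{-j}r)=1$ for $r>0$, and put $\psi_j(x)=\psi(2^{-j}|x|)$. After mollifying $\xi_j$ at a small enough scale, it is smooth near the support of $\psi_j$ and satisfies there
$$|\xi_j|\leq3\cdot2^j,\qquad|D\xi_j|\leq C_n(d+2),\qquad\xi_j\cdot\nabla V\geq\kappa V/4 .$$
Define $\xi=(4/\kappa)\sum_{j\geq j_0}\psi_j\xi_j$. At most two terms are nonzero at each point and $|\nabla\psi_j|\leq C2^{-j}$, so $D\xi$ is bounded. The field vanishes at the origin, and $\xi\cdot\nabla V\geq V$ outside a compact set.
\end{proof}

We will mostly use the normalized field $W=\xi/\jp{x}$, for which
\begin{equation}\label{W}
|W|\leq C,\qquad|DW|\leq C/\jp{x},\qquad W\cdot\nabla V\geq(V-C)/\jp{x}.
\end{equation}
We have no control on the higher derivatives of $W$, and none will be needed.

\subsection{The virial estimates}

In this subsection $V$ is tame. Our multipliers depend on the velocity only through $W\cdot v$, $\xi\cdot v$ and $H$. Since $XH=0$, the force enters only through its component along $\xi$, and the large transverse forces never appear.

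\begin{lema}\label{superlinear}
If $V(x)/|x|\to+\infty$, then \eqref{weighted} holds.
\end{lema}
\begin{proof}
Here $\kappa>1$. It is enough to consider $u\in C_c^\infty$. Put $f=(K-i\lambda)u$ and $\theta=\jp{x}^{(\kappa-1)/3}$, so that $\theta\geq1$ and $|\nabla\theta|\leq C\theta$. Identity \eqref{virial} with $G=\theta^2$ gives
$$\|\theta\nabla_vu\|^2\leq\|f\|\,\|\theta^2u\|+C\|\theta u\|\,\|\theta|v|u\| .$$
We combine this with \eqref{gauss}, Young's inequality and $\|\theta u\|^2\leq\|u\|\,\|\theta^2u\|$ to obtain
\begin{equation}\label{step1}
\|\theta\nabla_vu\|^2+\|\theta\jp{v}u\|^2\leq C\,\|\theta^2u\|\,\big(\|f\|+\|u\|\big).
\end{equation}

Now take $G=\theta^2\arctan s$, where $s=W\cdot v/\theta$. Then $|G|\leq2\theta^2$, $|\nabla_vG|\leq C\theta$ and
$$-XG=\frac{\theta\,W\cdot\nabla V}{1+s^2}-\frac{\theta^2\,v\cdot D(W/\theta)v}{1+s^2}-(v\cdot\nabla\theta^2)\arctan s .$$
By \eqref{W}, $W\cdot\nabla V\geq c\theta^3-C$ and $|D(W/\theta)|\leq C$. Moreover,
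$$\frac{\theta^4}{1+s^2}\geq\theta^4-\theta^4s^2\geq\theta^4-C\theta^2|v|^2 .$$
Hence $-XG\geq c\theta^4-C\theta^2\jp{v}^2$. By \eqref{virial} and \eqref{step1},
$$\|\theta^2u\|^2\leq C\big(\|f\|\,\|\theta^2u\|+\|\theta\jp{v}u\|^2+\|\theta\nabla_vu\|^2\big)\leq C\,\|\theta^2u\|\,\big(\|f\|+\|u\|\big),$$
which is \eqref{weighted}.
\end{proof}

\begin{lema}\label{linear}
Suppose that $\liminf V(x)/|x|>0$. Let $u_j\in C_c^\infty(\R^{2n})$ and $\lambda_j\in\R$ satisfy $\|u_j\|=1$ and $\|(K-i\lambda_j)u_j\|\to0$. Then $u_j$ does not tend to zero in $L^2_{\rm loc}$.
\end{lema}
\begin{proof}
By \eqref{energy} and \eqref{gauss}, $\|\nabla_vu_j\|\to0$ and $\|\jp{v}u_j\|\leq C$. The Cauchy--Schwarz inequality then gives $\|u_j/\jp{v}\|\geq c$.

Take $G=\arctan(W\cdot v)$. Both $G$ and $\nabla_vG$ are bounded, so \eqref{virial} shows that $\int|u_j|^2XG\,d\mu\to0$. On the other hand, by \eqref{W}, for every large $R$,
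$$-XG=\frac{W\cdot\nabla V-v\cdot DWv}{1+(W\cdot v)^2}\geq\frac{c}{\jp{v}^2}-\frac CR|v|^2-C_R\jp{v}^2\,\mathbf 1_{|x|\leq R},$$
with $c$ and $C$ independent of $R$. Integrate against $|u_j|^2$, and apply \eqref{gauss} to the last term for each $|x|\leq R$. This gives
$$c\leq o(1)+\frac CR+C_R\int_{|x|\leq R}|u_j|^2d\mu .$$
Fix $R$ with $C/R<c/2$. If $u_j\to0$ in $L^2_{\rm loc}$, the last integral tends to zero because $\|\jp{v}u_j\|$ is bounded. This is a contradiction.
\end{proof}

The last estimate uses weights that are polynomial in time, in the manner of H\'erau \cite{He}.

\begin{lema}\label{quadratic}
If $\liminf V(x)/|x|^2>0$, there are $t_1>0$ and $p>2$ such that $e^{-t_1K}$ is bounded from $L^2(\mu)$ to $L^p(\mu)$.
\end{lema}
\begin{proof}
Adding a constant to $V$, we assume that $V\geq c\jp{x}^2$. Then $|\xi|^2\leq CV$ and $|\xi\cdot v|\leq CH$. Let $u\in D(K)$ and $u_t=e^{-tK}u$.

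\emph{Gain of an exponential weight.} Choose $T>0$ such that $T^3H/6+T^2\xi\cdot v\geq H$. For $0\leq t\leq T$ and $0<\varepsilon<1$, put
$$\Phi=\varepsilon\big(t^3H/6+t^2\,\xi\cdot v\big).$$
By Proposition \ref{field}, $X(\xi\cdot v)\leq C|v|^2-V+C$. Also $2\varepsilon t\,\xi\cdot v\leq|v|^2/8+C\varepsilon^2t^2V$. Therefore
\begin{equation}\label{eikonal}
\partial_t\Phi+X\Phi+|\nabla_v\Phi|^2\leq\Big(\frac18+C\varepsilon\Big)|v|^2-\varepsilon t^2\Big(\frac12-C\varepsilon\Big)V+C\leq\frac{|v|^2}{4}+C,
\end{equation}
once $\varepsilon$ is fixed small enough.

For $M\geq1$, let $\psi$ be smooth with $0\leq\psi'\leq1$, $\psi\leq M+1$ and $\psi(s)=s$ for $s\leq M$. Let $\chi:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For $L\geq1$, the function
$$\Theta=\chi(H/L)\,e^{\psi(\Phi)/2}$$
has compact support in $(x,v)$, and $2|\nabla_v\Theta|^2\leq\psi'(\Phi)\,\Theta^2|\nabla_v\Phi|^2+Ce^M/L$. By \eqref{virial} with $G=\Theta^2$, followed by \eqref{eikonal} and \eqref{gauss},
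\begin{align*}
\frac{d}{dt}\|\Theta u_t\|^2&=\int|u_t|^2\big((\partial_t+X)\Theta^2+2|\nabla_v\Theta|^2\big)d\mu-2\|\nabla_v(\Theta u_t)\|^2\\
&\leq C\|\Theta u_t\|^2+Ce^ML^{-1}\|u\|^2 .
\end{align*}
We have $\Theta\leq1$ at $t=0$ and $\Phi\geq\varepsilon H$ at $t=T$. Apply Gronwall's lemma, let $L\to\infty$ and then $M\to\infty$. Since the semigroup is a contraction, we conclude that
\begin{equation}\label{expweight}
\|e^{\varepsilon H/2}u_t\|\leq C\|u\|,\qquad t\geq T .
\end{equation}

\emph{Gain of integrability.} Let $\phi\in C_c^\infty((T,T+3))$ be equal to $1$ on $[T+1,T+2]$, and put $w=\phi(t)e^{-H/2}u_t$. By \eqref{flat},
$$(\partial_t+v\cdot\nabla_x)w=\dv_v(\nabla_vw+w\nabla V)+\Big(\frac n2-\frac{|v|^2}{4}\Big)w+\phi'e^{-H/2}u_t .$$
The functions $w$, $\nabla_vw$, $w\nabla V$, $|v|^2w$ and $\phi'e^{-H/2}u_t$ have norm at most $C\|u\|$ in $L^2(\R^{1+2n})$. This follows from \eqref{expweight}, (T3) and the energy inequality $2\int_0^\infty\|\nabla_vu_t\|^2dt\leq\|u\|^2$. Taking the Fourier transform in $(t,x)$, Lemma \ref{averaging} gives
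$$\int\|w(t)\|^2_{H^{1/3}(\R^{2n})}dt\leq C\|u\|^2 .$$
By the Sobolev embedding, $\|w(t)\|_{L^q(\R^{2n})}\leq C\|u\|$ for some $t\in[T+1,T+2]$, where $q>2$ depends only on $n$.

Choose $\vartheta\in(0,1)$ so small that $p=2(1-\vartheta)+q\vartheta$ satisfies $p/2-1\leq\varepsilon(1-\vartheta)$. At this time $t$, H\"older's inequality and \eqref{expweight} give
$$\int|u_t|^pd\mu\leq\int|w|^pe^{(p/2-1)H}\leq\Big(\int|w|^2e^{\varepsilon H}\Big)^{1-\vartheta}\Big(\int|w|^q\Big)^{\vartheta}\leq C\|u\|^p,$$
where the unlabelled integrals refer to $dx\,dv$. The semigroup is a contraction on $L^p(\mu)$, so the lemma holds with $t_1=T+2$.
\end{proof}

\subsection{The transverse energy}

We now construct the examples. If $K$ has compact resolvent, an orthonormal sequence cannot be bounded in its graph norm. To exclude compactness it is therefore enough to find nonzero functions $u_j\in C_c^\infty$ with disjoint supports and $\|Ku_j\|\leq C\|u_j\|$. We take functions of the transverse energy. In the next two lemmas, $F$ is a smooth function equal to $1$ on $(-\infty,-1/2]$ and to $0$ on $[0,\infty)$.

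\begin{lema}\label{exA}
Let $V=P(xy)$, where $P(t)=t^3-3t$. Then $A$ has compact resolvent and $K$ does not.
\end{lema}
\begin{proof}
The one dimensional Witten Laplacian of $P$ has discrete spectrum, since $P'^2/4-P''/2$ tends to $+\infty$. Its kernel is trivial, because the constants are not in $L^2(e^{-P}dt)$. Hence
$$\int|h'|^2e^{-P}dt\geq c\int|h|^2e^{-P}dt,\qquad h\in C_c^\infty(\R).$$
Apply this with $t=xy$, first in the variable $y$ for fixed $x\neq0$, and then in $x$ for fixed $y\neq0$. Adding the results,
$$\|\nabla g\|^2\geq c\int(x^2+y^2)|g|^2d\nu,\qquad g\in C_c^\infty(\R^2).$$
By Rellich's theorem, $A$ has compact resolvent.

Denote the velocity by $(v_1,v_2)$, and let $E=v_2^2/2+P(xy)$ be the transverse energy. In its derivative the two large terms cancel:
$$XE=v_1\,yP'(xy),\qquad Xv_1=-yP'(xy).$$
Take a nonzero $\chi\in C_c^\infty((-1/2,1/2))$, and define for $j\geq2$
$$u_j=\chi(x-j)\,\chi(v_1)\,F(E)\,\mathbf 1_{-1<xy<2}.$$
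Since $P(-1)=P(2)=2$, the factor $F(E)$ vanishes near $xy=-1$ and near $xy=2$. So the $u_j$ are smooth, with disjoint compact supports. On these supports $v_1$, $v_2$ and $xy$ are uniformly bounded and $y=O(1/j)$. Hence $|Ku_j|\leq C$, the support has measure at most $C/j$, and $\|Ku_j\|^2\leq C/j$. As $P(1)=-2$, we have $F(E)=1$ when $|xy-1|$ and $|v_2|$ are small. Thus $\|u_j\|^2\geq c/j$.
\end{proof}

\begin{lema}\label{exB}
Let $V=x^2+\sin(x^3)$. Then $A$ has compact resolvent and $K$ does not.
\end{lema}
\begin{proof}
The density of $\nu$ lies between two constant multiples of $e^{-x^2}$. So $A$ has compact resolvent, as it does for the Gaussian.

Define $x_j$ by $x_j^3=2\pi j-\pi/2$, and let $J_j=\{|x^3-x_j^3|<\pi\}$. These intervals are disjoint and have length comparable to $x_j^{-2}$. On $J_j$,
$$V(x)-x_j^2=-\cos(x^3-x_j^3)+O(1/x_j).$$
For large $j$, the function $u_j=F(H-x_j^2)\mathbf 1_{J_j}(x)$ is therefore smooth, with compact support on which $v$ is uniformly bounded. We have $Xu_j=0$ and $|\cN u_j|\leq C$, so $\|Ku_j\|^2\leq Cx_j^{-2}e^{-x_j^2}$. Also $u_j=1$ when $|x^3-x_j^3|$ and $|v|$ are small, so $\|u_j\|^2\geq cx_j^{-2}e^{-x_j^2}$.
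\end{proof}

In the last example, a deep and very thin groove crosses a sequence of long plateaus. The reversible diffusion falls into it, whereas the inertial particle almost always flies across.

Let $\varphi\geq x^2$ be a smooth function on $\R$ that is equal to $c_j=4^{j+1}$ on $I_j=[2^j,3\cdot2^{j-1}]$, for every $j\geq1$. Let $\eta$ be the smooth log-concave probability density proportional to $e^{-1/(1-t^2)}$ on $(-1,1)$ and zero elsewhere. With $\delta(x)=\jp{x}^{-10}$, define $V$ by
\begin{equation}\label{groove}
e^{-V(x,y)}=e^{-\varphi(x)-y^2}+\frac{e^{-x^2}}{\delta(x)}\,\eta\Big(\frac{y}{\delta(x)}\Big).
\end{equation}
This potential is smooth and bounded below, and $\nu$ is finite.

\begin{lema}\label{exC}
For the potential \eqref{groove}, $\nu$ satisfies a Poincar\'e inequality, and there are $u_j\in D(K)$ such that $\|Ku_j\|/\|u_j-\Pi u_j\|\to0$.
\end{lema}
\begin{proof}
Write $\nu=\nu_1+\nu_2$ according to \eqref{groove}. The measure $\nu_2$ is the image of the log-concave measure $e^{-x^2}\eta(t)\,dx\,dt$ under the map $(x,t)\mapsto(x,\delta(x)t)$, which is Lipschitz on $\R\times[-1,1]$. So $\nu_2$ satisfies a Poincar\'e inequality.

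Let $g\in C_c^\infty(\R^2)$, let $m$ be its mean with respect to $\nu_2$, and put $h=g-m$. The Gaussian Poincar\'e inequality gives, for every $x$ and every $|y_0|\leq1$,
$$\int|h(x,y)|^2e^{-y^2}dy\leq C\int|\partial_yh(x,y)|^2e^{-y^2}dy+C|h(x,y_0)|^2 .$$
Put $y_0=\delta(x)t$ and integrate against $e^{-\varphi(x)}\eta(t)\,dx\,dt$. Since $\varphi\geq x^2$,
$$\int|h|^2d\nu_1\leq C\int|\nabla g|^2d\nu_1+C\int|h|^2d\nu_2\leq C\int|\nabla g|^2d\nu .$$
Thus $\nu$ satisfies a Poincar\'e inequality.

Let $F_0$ be smooth, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[0,\infty)$. Take a nonzero $\chi\in C_c^\infty((1,3/2))$ and put
$$u_j=\chi(2^{-j}x)\,F_0(H-c_j).$$
Since $XH=0$, we have $|Ku_j|\leq C\jp{v}^2$ everywhere, and so $u_j\in D(K)$.

Over $I_j$ and outside the groove $|y|\leq\delta(x)$, we have $V=c_j+y^2$. There $u_j=\chi(2^{-j}x)$ and $|Ku_j|\leq C2^{-j}|v|$. This region contributes at least $c\,2^je^{-c_j}$ to $\|u_j\|^2$, and at most $C2^{-j}e^{-c_j}$ to $\|Ku_j\|^2$.

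Over $I_j$ and inside the groove, the depth $D=c_j-V$ satisfies $-1\leq D\leq c_j+C$. The function $Ku_j$ vanishes unless $|v|^2/2\geq D-1$, and
$$e^{-V}\int_{|v|^2/2\geq D-1}\jp{v}^4d\gamma\leq Ce^{-V}(2+D)^2e^{-D}\leq C2^{4j}e^{-c_j}.$$
This part of the groove has area at most $C2^{-9j}$, so it contributes at most $C2^{-5j}e^{-c_j}$ to $\|Ku_j\|^2$.

Altogether, $\|Ku_j\|\leq C2^{-j}\|u_j\|$. The measure of the support of $u_j$ tends to zero, so $\|\Pi u_j\|=o(\|u_j\|)$.
\end{proof}

\subsection{Proofs}

\begin{proof}[Proof of Theorem \ref{Main}]
The implication (ii)$\Rightarrow$(i) is in Proposition \ref{semigroup}. The implication (i)$\Rightarrow$(iii), known from \cite{HN}, follows from \eqref{lift}.

Assume (iii). For every $M$ there is $R$ such that \eqref{exterior} holds. Otherwise there would be a sequence of unit vectors with bounded gradients and supports escaping to infinity, against compactness. For large $M$, the lower bound on $V$ gives $\int e^{-2M|x|}d\nu<\infty$. Lemma \ref{Agmon} then yields (iv).

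Assume (iv). Lemma \ref{superlinear} gives \eqref{weighted}. Let $u_j\in D(K)$ and $\lambda_j\in\R$ satisfy $\|(K+1-i\lambda_j)u_j\|\leq1$. By accretivity $\|u_j\|\leq1$. By \eqref{weighted}, \eqref{energy} and \eqref{gauss},
$$\|\jp{x}^{2(\kappa-1)/3}u_j\|+\|\jp{v}u_j\|\leq C .$$
So the mass of $u_j$ outside large balls of $\R^{2n}$ is uniformly small. By Lemma \ref{local}, $(u_j)$ is relatively compact in $L^2(\mu)$, and it tends to zero if $|\lambda_j|\to\infty$. Hence $(K+1)^{-1}$ is compact and $\|(K+1-i\lambda)^{-1}\|\to0$ as $|\lambda|\to\infty$. Proposition \ref{semigroup} gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Gap}]
Assume (i), for any smooth $V$. For $u\in D(K)$ we have $u-\Pi u=\int_0^\infty e^{-tK}Ku\,dt$, and therefore
\begin{equation}\label{inverse}
\|u-\Pi u\|\leq C\|Ku\| .
\end{equation}
Together with \eqref{lift}, this gives (ii).

Assume (ii). If $R$ is large and $g$ is supported in $|x|>R$, then $\|\Pi g\|\leq\|g\|/2$. So \eqref{exterior} holds for some $M>0$, and Lemma \ref{Agmon} gives (iii).

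Assume (iii). The space $\ker\Pi$ is invariant under the semigroup. By Proposition \ref{semigroup}, it is enough to show that $\|u\|\leq C\|(K-i\lambda)u\|$ on $D(K)\cap\ker\Pi$, uniformly in $\lambda\in\R$. If this fails, by density there are $u_j\in C_c^\infty$ and $\lambda_j\in\R$ with
$$\|u_j\|=1,\qquad\Pi u_j\to0,\qquad\|(K-i\lambda_j)u_j\|\to0 .$$
By Lemma \ref{local}, a subsequence converges in $L^2_{\rm loc}$ and weakly in $L^2(\mu)$ to some $u$, and $\Pi u=0$. By Lemma \ref{linear}, $u\neq0$. By Lemma \ref{local} again, $(\lambda_j)$ is bounded along this subsequence, and we may assume that $\lambda_j\to\lambda$.

By \eqref{energy}, $\nabla_vu=0$, so $u$ is a function of $x$. The limit equation is $v\cdot\nabla_xu=i\lambda u$ in the sense of distributions. Differentiating in $v$ gives $\nabla_xu=0$. Thus $u$ is a nonzero constant with zero mean, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Entropy}]
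A logarithmic Sobolev inequality gives $\int e^{b|x|^2}d\nu<\infty$ for some $b>0$, by Herbst's argument (\cite{BGL}, section 5.4). The quadratic growth then follows from Lemma \ref{pointwise}.

Assume this growth, and normalize $\mu$ to be a probability. The passage from Lemma \ref{quadratic} to the entropy is standard (compare \cite{Wa}), and we recall it. Interpolating with the contraction on $L^\infty$, the operator $e^{-t_1K}$ maps $L^r$ to $L^{rp/2}$ for every $r\geq2$. So one of its powers maps $L^2$ to $L^4$. By Theorem \ref{Gap}, there is then $t_2>0$ such that $\mathcal P=e^{-t_2K}$ satisfies $\|\mathcal Pg\|_{L^4}\leq\|g\|/3$ whenever $\Pi g=0$.

Let $u=m+g$ be real, with $m=\Pi u$, and put $a=\|\mathcal Pg\|_{L^4}$. Then
$$\|\mathcal Pu\|_{L^4}^4\leq m^4+6m^2a^2+4|m|a^3+a^4\leq m^4+8m^2a^2+3a^4\leq(m^2+\|g\|^2)^2=\|u\|^4 .$$
So the positive operator $\mathcal P$ has norm one from $L^2$ to $L^4$, as well as on $L^1$. By the Riesz--Thorin theorem,
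$$\|\mathcal Pu\|_{L^{1/(1-3s/4)}}\leq\|u\|_{L^{1/(1-s/2)}},\qquad0\leq s\leq1 .$$
For bounded $u\geq0$, equality holds at $s=0$. Differentiating there gives $\Ent(\mathcal Pu)\leq\frac23\Ent(u)$, and this extends to all $u$ of finite entropy by truncation. By Jensen's inequality the entropy does not increase along the semigroup, and iteration gives the result.
\end{proof}

Corollary \ref{Main_Cor} follows from Theorem \ref{Main} and Lemma \ref{pointwise}. Parts (a) and (b) of Theorem \ref{Counter} are Lemmas \ref{exA} and \ref{exB}. Part (c) follows from Lemma \ref{exC}, whose sequence violates \eqref{inverse}.

\end{document}
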